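# The sample complexity of online principal component estimation with nearly linear memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Online principal component analysis (PCA) estimates the leading eigenvector of a $d\times d$ covariance matrix in one pass, storing about $d$ numbers. Its known error bounds nearly match minimax rates, which suggests that saving memory costs almost no data. We show that the cost can be polynomial, and we determine it up to logarithmic factors. Let $\gamma_i$ be the distance from the largest eigenvalue to the $i$th, and let $\gamma=\gamma_2$. For well-conditioned Gaussian data of unit scale, about $\sum_i\gamma_i^{-2}$ samples suffice for classical PCA, while the best bounds for Oja's iteration require $\gamma^{-1}\sum_i\gamma_i^{-1}$. We give a one-pass algorithm with nearly linear memory that needs only $\gamma^{-1/2}\sum_i\gamma_i^{-3/2}$ samples, and from there on is nearly as accurate as classical PCA. We prove that no one-pass algorithm with $d^{1.001}$ bits does better, for any prescribed lower bounds on the gaps that allow $d^{0.999}$ eigenvalues near the top. In particular, there are Gaussian problems that classical PCA solves with about $d$ samples and for which online PCA needs about $d/\sqrt\gamma$.

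## 1. Introduction

Classical PCA diagonalizes the empirical covariance matrix, so it stores $d^2$ numbers. Oja [21] proposed an iteration that stores one vector and updates it after each sample, and Oja and Karhunen [22] extended it to subspaces. The basic question about such methods is how much more data they need than classical PCA.

The results of the last decade point to the answer "hardly any". Oja's iteration nearly matches the matrix Bernstein bound [1, 12, 13, 14]. Li et al. [16] and Liang, Guo, Wang, Li and Lin [18] proved that it attains the minimax rate for sub-Gaussian data up to a logarithm; see also [17, 30]. With averaging, it has the first-order error of classical PCA [24].

These comparisons are either asymptotic in the sample size or made at the worst spectrum with a given gap. At that spectrum all the unwanted eigenvalues are equal, and classical PCA is slow too. The comparisons leave open what happens when only a small fraction of the eigenvalues are close to the top.

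In this paper we answer the question for such spectra. First, a one-pass method with several momentum vectors improves polynomially on all the online guarantees known to us. Second, this method is optimal up to logarithms among all algorithms with nearly linear memory, whatever computations they perform. Since it can still be polynomially worse than classical PCA, no such algorithm matches classical PCA in general. To our knowledge, this is the first separation of this kind for ordinary PCA with independent Gaussian samples.

Section 2 states the problem and reviews earlier results. Section 3 describes the algorithm. Section 4 states three theorems and explains the ideas behind them. Sections 5 and 6 contain the proofs, and Section 7 concludes. Two auxiliary arguments are in Appendix A.

*Notation.* We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_{\rm F}$ for the Frobenius norm, and $\Theta(u,v)$ for the angle between the lines spanned by $u$ and $v$. We write $\mathrm E[Y;\mathbb A]=\mathrm E[Y\mathbf 1_{\mathbb A}]$. The letters $C,c$ denote positive absolute constants that may change from line to line.

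## 2. Related Work

Let $X\in\mathbb R^d$ have mean zero and covariance $\Sigma$, with eigenvalues $\lambda_1>\lambda_2\ge\dots\ge\lambda_d\ge0$ and leading unit eigenvector $u_1$. We scale so that $1/2\le\lambda_1\le1$. The task is to estimate $u_1$ from $n$ independent copies of $X$.

A *gap profile* is a sequence $0<\gamma=\gamma_1=\gamma_2\le\dots\le\gamma_d\le1$. We say that $\Sigma$ *obeys* it if $1/2\le\lambda_1\le1$ and $\lambda_1-\lambda_i\ge\gamma_i$ for $i\ge2$. Define
$$
S=\sum_{i=1}^d\frac{\lambda_i}{\gamma_i^2},\qquad
R=\frac1{\sqrt\gamma}\sum_{i=1}^d\frac{\lambda_i^2}{\gamma_i^{3/2}},\qquad
\varphi=\sum_{i=1}^d\frac{\lambda_i}{\gamma_i}.
$$
Then $S\le\varphi/\gamma$, and the Cauchy–Schwarz inequality gives $R\le(S\varphi/\gamma)^{1/2}$.

The quantity $S$ is the benchmark. For Gaussian data and $n\to\infty$, the mean of $\sin^2\Theta$ for classical PCA is asymptotic to $n^{-1}\sum_{i\ge2}\lambda_1\lambda_i/(\lambda_1-\lambda_i)^2$ [2]. We use the following finite-sample form, only for comparison. It is proved in Appendix A.1.

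**Lemma 2.1.** *If $X$ is Gaussian and $n\ge CS\ln^2(nd)$, then with probability at least $0.9$ the leading eigenvector $\hat u$ of the empirical covariance matrix satisfies $\tan^2\Theta(\hat u,u_1)\le CS\ln^2(nd)/n$.*

For Oja's iteration, [16, 18] prove, for large $n$, an error bound of order
$$
\frac{\varphi}{\gamma}\,\frac{\ln n}{n}.
$$
Pham, Rinaldo and Sarkar [24] obtain a leading term of order $S/n$ by averaging, after a long initial phase. Shift-and-invert [10] and momentum [7] have also been applied to online PCA. As far as we know, none of these results gives a nontrivial bound for $n\ll\varphi/\gamma$.

Earlier lower bounds concern other questions. Minimax bounds [29] apply equally to classical PCA. Dey [8] shows that Oja's iteration itself loses a factor $\ln d$ in the spiked model. Other bounds treat matrix–vector queries [3, 28] or adversarial streams [25]. Tradeoffs between memory and sample size are known for sparse PCA [11, 26], tensor PCA [9] and linear regression [23, 27].

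## 3. Online PCA with Aggregated Momentum

We apply the power method to
$$
f(\Sigma),\qquad f(\lambda)=\frac{\eta}{\eta+\mu-\lambda},
$$
and move the shift $\mu$ towards $\lambda_1$ in stages, as in [10]. Each product with $f(\Sigma)$ is approximated by a stochastic iteration with one momentum vector for each dyadic time scale. This is the aggregated momentum of Lucas et al. [19]. Acceleration under sampling noise was proved for least squares in [15]. Our analysis by generating functions follows Yarotsky and Velikanov [32] and Yarotsky [31].

Let $\ell=\lceil C_0\ln(nd)\rceil$, where $C_0$ is a large absolute constant, and let $J$ be the largest integer with $\ell^2J2^J\le n$. Put
$$
\omega=2^{-J},\quad \rho=1-\omega,\quad \beta_j=1-2^{-j},\quad
A(z)=\alpha\sum_{j=0}^J\frac{z}{(1-z)(1-\beta_jz)},
$$
where the stepsize $\alpha$ is determined by $A(\rho^2)=1/\eta$.

**Algorithm 3.1** (the random linear map $u\mapsto\Phi u$, given $\mu,\eta$).

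1. Set $y_0=0$ and $p_0=\dots=p_J=0$.
2. For $t=0,\dots,J2^J-1$, take a new sample $X_t$ and set
$$
p_j\leftarrow\beta_jp_j+u-\mu y_t+X_tX_t^{\rm T}y_t\quad(0\le j\le J),\qquad y_{t+1}=y_t+\alpha\sum_jp_j .
$$
3. Return $\Phi u=\eta(1-\rho^2)\sum_{t\le J2^J}\rho^{2t}y_t$, accumulated during step 2.

**Algorithm 3.2** (online PCA, given $n,\gamma$). Start with $\mu=1$ and $\eta=1/2$, and repeat:

1. Draw $\xi\sim N(0,I_d)$ and compute $y=\Phi_\ell\cdots\Phi_1\xi$ by $\ell$ calls of Algorithm 3.1.
2. If $\eta\le\gamma$, return $\hat u=y/|y|$.
3. Set $\mu\leftarrow\min\{1,\ \mu+\tfrac54\eta-\eta|y|^{-1/\ell}\}$, and then $\eta\leftarrow\eta/2$.

The dyadic time scales provide some damping at every frequency, in the following sense.

**Lemma 3.1.** *Suppose $J\ge1$ and $J\omega^2\le c\eta$. For $h\in[0,1]$, the function $G_h=A/(1+hA)$ is analytic in $|z|<1$, and*
$$
|G_h(\rho e^{i\theta})|\le CJ^2\min\Big\{\frac{\omega^2}{\eta\theta^2},\ \frac1{\eta+h}\Big\}\qquad(|\theta|\le\pi).
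$$

*Proof.* The term $j=J$ of $A(\rho^2)$ shows that $\alpha\le24\omega^2/\eta$. In the unit disc $|1-\beta_jz|\ge|1-z|/2$, so
$$
|A(z)|\le\frac{CJ\omega^2}{\eta|1-z|^2}.\tag{3.1}
$$
In particular $|A|\le1/2$ when $\operatorname{Re}z\le0$. For $z=re^{i\theta}$,
$$
\operatorname{Im}\frac z{(1-z)(1-\beta_jz)}=\frac{(1/r-\beta_jr)\,r^2\sin\theta}{|1-z|^2\,|1-\beta_jz|^2}.\tag{3.2}
$$
These terms all have the same sign, so $A(z)$ is real only for real $z$. There $A\ge-1/2$. Hence $1+hA$ has no zero in the disc.

We claim that $|G_h|\le CJ\min\{|A|,1/h\}$ on $|z|=\rho$. There are three cases.

- If $|\theta|\ge\pi/2$, this follows from $|A|\le1/2$.
- If $|\theta|\le\omega/4$, the arguments of $z$, $1-z$ and $1-\beta_jz$ are at most $1/4$ in modulus. So $\operatorname{Re}A\ge0$ and $|1+hA|\ge\max\{1,h|A|\}$.
- Otherwise choose $j$ with $|\theta|/2\le2^{-j}\le4|\theta|$. That term of (3.2) gives $|\operatorname{Im}A|\ge c\alpha/\theta^2\ge c|A|/J$. Now use $|1+hA|\ge|\operatorname{Im}A|\max\{h,1/|A|\}$.

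The lemma follows from the claim, (3.1) and $|1-z|\ge c\max\{\omega,|\theta|\}$. ∎

## 4. Main Results

An *$m$-bit one-pass algorithm* has a state that takes at most $2^m$ values. After each sample, the new state is an arbitrary measurable function of the old state, the sample, the time, and a random seed independent of the data. The output is a unit vector $\hat u$ determined by the final state and the seed. Computation within a step is unrestricted.

### 4.1 Three Main Theorems

The first theorem limits how finely such an algorithm can resolve a spectrum. Let
$$
Q=d^{1/400},\qquad k=\lceil d/Q\rceil,\qquad 2\le L\le Q^{1/6},\qquad 0<g\le1/8,
$$
with $L$ an integer. Take the Chebyshev nodes of $[0,g]$,
$$
x_j=g\cos^2\frac{(2j-1)\pi}{4L},\qquad j=1,\dots,L.
$$
Draw $k_1,\dots,k_L$ independently and uniformly from $\{k,\dots,2k-1\}$. Let $P_1,\dots,P_L$ be the projectors onto uniformly random, mutually orthogonal subspaces of these dimensions, and let $P=\sum_jP_j$. Put
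$$
\Sigma_0=I+\sum_jx_jP_j,\qquad w\sim N\big(0,\ I+(d/k-1)P\big).\tag{4.1}
$$

**Theorem 4.1.** *Let $d$ be sufficiently large. Consider a one-pass algorithm with at most $dQ$ bits that has free access to $w$ and reads $n$ independent samples from $N(0,\Sigma_0)$. Its output satisfies*
$$
\mathrm E|P_1\hat u|^2\le\frac CL\Big(\frac{ng^2}d+\ln d\Big).
$$

Thus isolating the top eigenspace costs order $L$ batches of $d/g^2$ samples. The second theorem turns this into a lower bound for PCA with a simple leading eigenvalue.

**Theorem 4.2.** *Let $d$ be sufficiently large. Fix a gap profile with $\gamma_d\le1/16$ and $\gamma_i\le2\gamma$ for all $i\le d^{0.999}$. Suppose that a one-pass algorithm with at most $d^{1.001}$ bits achieves $\sin^2\Theta(\hat u,u_1)\le1/2$ with probability at least $1/2$, for every centered Gaussian distribution whose covariance obeys the profile. Then*
$$
n\ge\frac{c\,R_*}{\ln^2d},\qquad R_*=\frac1{\sqrt\gamma}\sum_{i=1}^d\gamma_i^{-3/2}.
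$$

The third theorem gives the matching upper bound. It needs only fourth moments, so it covers the sub-Gaussian distributions of [16, 18].

**Theorem 4.3.** *Suppose that $\Sigma$ obeys a gap profile and that $\mathrm E(a^{\rm T}X)^4\le\psi(a^{\rm T}\Sigma a)^2$ for all $a$. There is an absolute constant $C_1$ such that, if*
$$
n\ge C_1\psi(S+R)\,\ell^9,\tag{4.2}
$$
*then Algorithm 3.2 reads at most $n$ samples and, with probability at least $0.9$,*
$$
\sin^2\Theta(\hat u,u_1)\le C\psi\,\frac{S\,\ell^7}n .
$$
*It stores $O(d\ell)$ numbers and uses $O(d\ell)$ operations per sample. The same guarantee holds with $O(d\ell^2)$ bits of memory.*

**Remark 4.1.**

1. Every $\Sigma$ that obeys the profile has $S+R\le2R_*$. So for each profile in Theorem 4.2 with $\gamma\ge d^{-O(1)}$, the sample complexity with nearly linear memory is $R_*$, up to logarithms.

2. Let $d^{-0.0005}\le\gamma\le1/16$. Take $\gamma_i=\gamma$ for $i\le d\gamma^2$ and $\gamma_i=1/16$ otherwise. Then $S\le Cd$ and $R_*\asymp d/\sqrt\gamma$. Classical PCA succeeds with $O(d\ln^2d)$ samples, but every algorithm with $d^{1.001}$ bits needs $cd/(\sqrt\gamma\ln^2d)$.

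3. Take $\gamma_i=\max\{\gamma,(i/d)^{1/a}/16\}$ with $\gamma\le1/16$ and $\gamma^a\ge d^{-0.001}$. Then order $ds^a$ eigenvalues may lie within $s\ge\gamma$ of the top. Up to logarithms and constants depending on $a$, the three sample sizes are as follows.

   | | classical PCA, $S$ | optimal online, $R_*$ | earlier online bound, $\varphi/\gamma$ |
   |---|---|---|---|
   | $a\le1$ | $d\gamma^{a-2}$ | $d\gamma^{a-2}$ | $d\gamma^{a-2}$ |
   | $1\le a\le3/2$ | $d\gamma^{a-2}$ | $d\gamma^{a-2}$ | $d/\gamma$ |
   | $3/2\le a\le2$ | $d\gamma^{a-2}$ | $d/\sqrt\gamma$ | $d/\gamma$ |
   | $a\ge2$ | $d$ | $d/\sqrt\gamma$ | $d/\gamma$ |

   Online PCA keeps up with classical PCA exactly until $a=3/2$, which is the square-root edge of random matrix theory.

4. The lower bound carries over to $p$-dimensional principal subspaces. Append $p-1$ known, independent coordinates of larger variance. An estimated subspace contains a unit vector orthogonal to these coordinates, and its angle to $u_1$ is at most the largest canonical angle of the estimate.

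### 4.2 Discussion of the Proving Techniques

If the algorithm could only multiply vectors by $\Sigma_0$, Theorem 4.1 would be a statement about polynomials of low degree. Chebyshev nodes of high multiplicity are used in that setting in [3]. An arbitrary algorithm presents three difficulties.

1. Its output is not a polynomial in $\Sigma_0$. We add one more eigenvector $v$, with eigenvalue $1+x$, in the spirit of the cavity method. We then study the overlap of $\hat u$ with $v$ as a function of $x$. This is an instance of the polynomial method [20].

2. The posterior of $v$ may be complicated. But when $x$ is a node, $v$ is one of more than $k$ interchangeable directions, so the memory holds little Fisher information about it. This step uses the idea of Barnes, Han and Özgür [4] for bounding the Fisher information of a short message. It implies that the second moments of the posterior nearly obey a closed linear recursion. The solution of this recursion is close to a polynomial in $x$ of degree $O(ng^2/d+\ln d)$.

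3. The errors in this recursion are only polynomially small, and a norm bound would let them grow exponentially. We avoid this by absorbing each error into a small multiplicative change of the exact likelihood. Later updates multiply the likelihood pointwise, so they do not amplify such a change.

## 5. Proof of Theorem 4.1

Section 5.1 introduces the extra eigenvector. Section 5.2 studies one block of samples. Section 5.3 compares the exact and truncated likelihoods, and Section 5.4 finishes the proof. Throughout, $d$ is sufficiently large.

### 5.1 Simplification

We fix the seed. We may assume $L\ge\ln d$ and $n\le Ld/g^2$, since otherwise the claim is trivial. Put
$$
\delta=L^{-4},\qquad b=\lfloor\delta d/g^2\rfloor,\qquad N=\lceil n/b\rceil,\qquad K=Q^8 .
$$
Then
$$
N\delta\le2ng^2/d+1\le3L,\qquad N\le Q,\qquad 1/Q\le\delta=o(1).\tag{5.1}
$$
Also $e^{-Q}$ is smaller than any fixed power of $1/d$. Pad the stream with ignored samples to $N$ blocks of length $b$. Let $M_t$ be the state after block $t$, and let $\tau_t=(w,M_1,\dots,M_t)$.

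The space $\mathcal H=\ker P$ has dimension $D\in[d/2,d]$. Let $\sigma$ be the uniform probability measure on its unit sphere. Write $\Pr_0$ for the experiment of the theorem. For $1\le j\le L$, define $\Pr_j$ by drawing the projectors as before, drawing $v\sim\sigma$, and replacing $P_j$ by $P_j+vv^{\rm T}$ in the laws of $w$ and of the samples. The samples then have covariance $\Sigma=\Sigma_0+x_jvv^{\rm T}$. Orthogonal invariance gives two facts.

- **(S1)** The experiment $\Pr_j$ is that of the theorem with $k_j$ uniform on $\{k+1,\dots,2k\}$. So the law of $(\Sigma,\hat u)$ under $\Pr_j$ is within $1/k$, in total variation, of the law of $(\Sigma_0,\hat u)$ under $\Pr_0$.
- **(S2)** Under $\Pr_j$, given $(\Sigma,\tau_t)$, the vector $v$ is uniform on the unit sphere of the eigenspace of $1+x_j$.

Fix $\Sigma_0$. For complex $|x|\le2g$ define
$$
\Lambda_t^x(v)=\prod_{X\in\text{block }t}(1+x)^{-1/2}\exp\frac{x(X^{\rm T}v)^2}{2(1+x)},\qquad F_t^x(v)=\mathrm E_0[\Lambda_t^x(v)\mid\Sigma_0,\tau_t],
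$$
$$
Z_0(v)=\sqrt{k/d}\,\exp\big(\tfrac12(1-k/d)(w^{\rm T}v)^2\big),\qquad Z_t^x=Z_0F_1^x\cdots F_t^x .
$$
These functions are even in $v$ and analytic in $x$. A superscript $j$ will mean $x=x_j$. Then $Z_t^j(v)$ is the likelihood ratio of $\tau_t$, given $(\Sigma_0,v)$, under $\Pr_j$ against $\Pr_0$. Hence $z_t^j=\int Z_t^j\,d\sigma$ is the likelihood ratio given $\Sigma_0$ alone, and $\pi_t^j=Z_t^j/z_t^j$ is the posterior density of $v$. A Gaussian integral gives
$$
\mathrm E_0\big[\Lambda_t^x(v)\overline{\Lambda_t^x(v')}\big]=\big(1-|x|^2(v^{\rm T}v')^2\big)^{-b/2}.\tag{5.2}
$$

Write $\|\cdot\|_p$ for the norm of $L^p(\sigma)$, with $\|\cdot\|=\|\cdot\|_2$. Write $f_{[i]}$ for the component of $f$ in the spherical harmonics of degree $i$. We use three standard facts.

- **(H1)** A harmonic $Y$ of degree $i$ satisfies $\|Y\|_p\le(p-1)^{i/2}\|Y\|$ for $p\ge2$ [5].
- **(H2)** $\int f^2\ln(f^2/\|f\|^2)\,d\sigma\le\frac2{D-1}\int|\nabla f|^2d\sigma$, where $\nabla$ is the spherical gradient [5].
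- **(H3)** By the Funk–Hecke formula [6], the kernel $(v^{\rm T}v')^{2r}$ acts on harmonics of degree $2i$ as the scalar
$$
m_r\prod_{l=0}^{i-1}\frac{2r-2l}{D+2r+2l},\qquad m_r=\prod_{l=0}^{r-1}\frac{2l+1}{D+2l}.
$$

Let $\mathcal V$ be the span of the harmonics of degrees $0$ and $2$, that is, the quadratic forms restricted to the sphere. Let $\Pi$ be the orthogonal projector onto $\mathcal V$. This space is rotation invariant and has dimension at most $D^2$, so
$$
\|q\|_\infty\le D\|q\|\quad(q\in\mathcal V),\qquad\|\Pi f\|\le D\|f\|_1 .\tag{5.3}
$$
On $\mathcal V$ we also use the norm $\|q\|_*^2=\|q_{[0]}\|^2+\|q_{[2]}\|^2/D$. The *truncated likelihood* is
$$
\widetilde Z_0^x=\Pi Z_0,\qquad\widetilde Z_t^x=\Pi(\widetilde Z_{t-1}^xF_t^x).
$$

### 5.2 Increments by One Block

Write $\mathrm E'$ for $\mathrm E_0[\,\cdot\mid\Sigma_0,\tau_{t-1}]$.

**Lemma 5.1.**

1. *If $|x|\le2g$ and $f\in L^2(\sigma)$ is even and determined by $(\Sigma_0,\tau_{t-1})$, then, with $0^0=1$,*
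$$
\mathrm E'\|\Pi(fF_t^x)\|_*^2\le\|\Pi f\|_*^2+C\delta\sum_{i\ge0}\min\{(2i/D)^i,8^{-i}\}\,\|f_{[2i]}\|^2 .
$$
2. *For $x\in[0,g]$ we have $\int F_t^xd\sigma=1+U_1+U_2$, where $\mathrm E'U_1^4+\mathrm E'U_2^2\le C\delta^2$.*

*Proof.* Let $a_r$ be $m_r$ times the coefficient of $s^{2r}$ in $(1-|x|^2s^2)^{-b/2}$. Then $a_0=1$ and
$$
a_{r+1}\le|x|^2\frac{b+2r}{D+2r}\,a_r\le\Big(8\delta+\frac1{16}\cdot\frac{2r}{D+2r}\Big)a_r .
$$
Therefore $a_r\le C\delta^{\min\{r,2\}}10^{-r}$.

(1) By Jensen's inequality we may replace $F_t^x$ by $\Lambda_t^x$. The quadratic form $\|\Pi f\|_*^2$ has kernel
$$
\kappa(s)=\frac{D-2}{2D}+\frac{D+2}2s^2,\qquad s=v^{\rm T}v' .
$$
By (5.2), the form $\mathrm E'\|\Pi(f\Lambda_t^x)\|_*^2$ has kernel
$$
\kappa(s)(1-|x|^2s^2)^{-b/2}=\kappa(s)+\sum_{r\ge1}c_rs^{2r},
$$
where
$$
0\le c_rm_r\le a_r+ra_{r-1}\mathbf 1_{r\ge2}\le C\delta8^{-r}.
$$
By (H3), the eigenvalue of the sum on degree $2i$ is at most $C\delta\sum_{r\ge i}8^{-r}\min\{1,(2r/D)^i\}$. The claim follows from $r^i\le i!\,e^r$.

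(2) The coefficient of $x^r$ in $\Lambda_t^x(v)$ is a combination of Hermite polynomials of degree $2r$ in the samples. So the terms of the Taylor series of $\int\Lambda_t^xd\sigma$ are orthogonal, and by (5.2) the $r$th has second moment $a_r$. The terms with $r\ge2$ have total second moment at most $C\delta^2$. The term $r=1$ is distributed as $\frac x{2D}(\chi^2_{bD}-bD)$, whose fourth moment is at most $C\delta^2$. Conditioning on $\tau_t$ does not increase these moments. ∎

For a smooth, positive, even probability density $\pi$, put $\Gamma=|\nabla\ln\pi|^2/D$. Call $\pi$ *regular* if $\|\Gamma\|_{L^Q(\pi)}\le Q^7$. The next lemma is the only place where the size of the memory matters.

**Lemma 5.2.** *For all $j$ and $0\le t\le N$, $\Pr_j\{\pi_t^j\text{ is not regular}\}\le e^{-3Q}$.*

*Proof.* Let
$$
\Xi=\mathrm E_j\Big[\sum_{s\le tb}(X_sX_s^{\rm T}-\Sigma)\ \Big|\ \Sigma,\tau_t\Big],
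$$
and let $P'$ project onto $\mathcal H\cap v^\perp$. Differentiating the likelihood and using $P'\Sigma v=0$ gives
$$
\nabla\ln\pi_t^j(v)=(1-k/d)(w^{\rm T}v)P'w+\frac{x_j}{1+x_j}P'\,\Xi v .\tag{5.4}
$$

Let $e^{-\iota}$ be the probability, given $(\Sigma,w)$, of the observed states $M_1,\dots,M_t$. There are at most $2^{Q^2d}$ sequences of states, so $\Pr_j\{\iota>Q^2d+s\}\le e^{-s}$.

Let $B$ be symmetric with $\|B\|_{\rm F}=1$. Since $\Sigma\preceq2I$ and $g\le1/8$, a sample $X\sim N(0,\Sigma)$ satisfies
$$
\ln\mathrm E\exp\big(g(X^{\rm T}BX-\operatorname{tr}B\Sigma)\big)\le8g^2 .
$$
Conditioning on the observed states multiplies an exponential moment by at most $e^\iota$. Jensen's inequality, with $B$ proportional to $\Xi$, therefore gives
$$
g\|\Xi\|_{\rm F}\le\iota+8g^2Nb\le\iota+8Qd .
$$
So $g\|\Xi\|_{\rm F}$ has $L^{2Q}$ norm at most $CQ^2d$.

The matrix $\Xi$ is a function of $(\Sigma,\tau_t)$. By (S2), given this pair, $(a^{\rm T}v)^2$ has $L^Q$ norm at most $CQ/k$ for every unit vector $a$. Hence $|\Xi v|^2$ has conditional $L^Q$ norm at most $CQ\|\Xi\|_{\rm F}^2/k$. The second term of (5.4) thus contributes at most $CQ^5d^2/(kD)\le CQ^6$ to the $L^Q$ norm of $\Gamma(v)$. The first contributes at most $CQ^2$, because $w^{\rm T}v\sim N(0,d/k)$ and $|P'w|^2\sim\chi^2_{D-1}$ are independent.

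Thus $\mathrm E_j\int\Gamma^Q\pi_t^j\,d\sigma\le(CQ^6)^Q$, and Markov's inequality gives the bound $(C/Q)^Q\le e^{-3Q}$. ∎

**Lemma 5.3.** *Let $\pi$ be regular.*

1. *$\int_{\{\pi>e^K\}}\pi\,d\sigma\le2e^{-Q}$.*
2. *$\|q\|_{L^4(\pi)}\le CK\|q\|$ for all $q\in\mathcal V$.*
3. *For each real $f\in\mathcal V$ there is an even function $\zeta$ with $\Pi(\zeta\pi)=f$ and $\|\zeta\|_\infty\le K^{10}\|f\|$.*

*Proof.* (1) Let $p(a)$ be the $\pi$-probability that $\ln\pi>a$. Apply (H2) to $\sqrt\pi\min\{1,(\ln\pi-a)_+\}$. This function vanishes outside a set of $\sigma$-measure at most $e^{-a}$. By Jensen's inequality, the left side of (H2) is therefore at least $a\,p(a+1)$. Hence
$$
a\,p(a+1)\le9\int_{\{\ln\pi>a\}}\Gamma\pi\,d\sigma\le9eQ^7\big(p(a)+e^{-Q}\big),
$$
where we split the integral at $\Gamma=eQ^7$. So $p(a+1)\le(p(a)+e^{-Q})/2$ for $a\ge50Q^7$. Iterating proves (1).

(2) Write $\pi=\pi'+\pi''$ with $\pi'=\pi\mathbf 1_{\pi\le e^K}$. Then $\|\pi'\|_{K/(K-1)}\le e$. Hölder's inequality and (H1) give $\int q^4\pi'd\sigma\le e(4K)^4\|q\|^4$. By (1) and (5.3), $\int q^4\pi''d\sigma\le2e^{-Q}D^4\|q\|^4$.

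(3) It suffices to prove that
$$
\mathrm E_\pi|q|\ge K^{-10}\qquad\text{for real }q\in\mathcal V\text{ with }\|q\|=1.\tag{5.5}
$$
Indeed, the Hahn–Banach theorem then extends $q\mapsto\int qf\,d\sigma$ to $L^1(\pi)$ with norm at most $K^{10}\|f\|$. We take for $\zeta$ the even part of the function representing this extension.

First let $a\in\mathcal H$ be a unit vector, $y=a^{\rm T}v$ and $s=D\,\mathrm E_\pi y^2$. On the sphere $\Delta y=-(D-1)y$ and $|\nabla y|^2=1-y^2$. Integration by parts gives
$$
1=s-\mathrm E_\pi[y\,\nabla y\cdot\nabla\ln\pi]\le s+(sQ^7)^{1/2}.
$$
Hence $s\ge1/(4Q^7)$. Summing over the eigenvectors of a symmetric operator $B$ on $\mathcal H$, we get
$$
D\,\mathrm E_\pi|Bv|^2\ge\|B\|_{\rm F}^2/(4Q^7).\tag{5.6}
$$

Now write $q=q_0+q_2$, where $q_0$ is constant and $q_2=Dv^{\rm T}Bv$ with $\operatorname{tr}B=0$. Then $\|q_2\|^2=2D\|B\|_{\rm F}^2/(D+2)$. If $\|B\|_{\rm F}\le c/K$ for a small $c$, part (2) gives $\mathrm E_\pi|q|\ge|q_0|-\mathrm E_\pi|q_2|\ge1/2$.

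Otherwise use the identity $|\nabla q|^2/D=4D|Bv|^2-4q_2^2/D$. By (5.6) and part (2), $\mathrm E_\pi|\nabla q|^2/D\ge K^{-3}$. Since $\Delta q=-2Dq_2$, integration by parts gives
$$
\mathrm E_\pi|\nabla q|^2/D=\mathrm E_\pi[qW],\qquad W=2q_2-\nabla q\cdot\nabla\ln\pi/D .
$$
We have $|W|\le2|q_2|+2(D|Bv|^2\,\Gamma)^{1/2}$, and $D|Bv|^2$ is an element of $\mathcal V$ of norm at most $\sqrt3$. So $\|W\|_{L^4(\pi)}\le CK$. By Hölder's inequality,
$$
K^{-3}\le(\mathrm E_\pi|q|)^{1/2}\,\|q\|_{L^2(\pi)}^{1/2}\,\|W\|_{L^4(\pi)}\le CK^{3/2}(\mathrm E_\pi|q|)^{1/2}.
$$
This proves (5.5). ∎

**Lemma 5.4.** *Fix $(\Sigma_0,\tau_{t-1})$ and $j$ such that $\pi=\pi_{t-1}^j$ is regular. Let $f=\chi\pi$, where $\chi$ is even and $|\chi|\le2$. Put $r=z_t^j/z_{t-1}^j$. Then*
$$
\mathrm E'\big\|\Pi\big((f-\Pi f)F_t^j\big)\big\|\le CK^3/\sqrt D,\qquad
\mathrm E'\big[1+r;\ |r-1|>\tfrac12\big]\le C\delta^2 .
$$

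*Proof.* Split $f=f'+f''$ according to $\pi=\pi'+\pi''$. Since $F_t^j\ge0$ and $\mathrm E'F_t^j(v)=1$, (5.3) shows that $f''$ contributes at most $4D(D+1)e^{-Q}$ to the first bound.

For the other part, $\|f'\|^2\le4e^K$. Duality and (H1) give $\|f'_{[2i]}\|\le2eK^i$. Apply Lemma 5.1(1) to $f'-\Pi f'$ and use $\|\cdot\|^2\le D\|\cdot\|_*^2$. This gives
$$
\mathrm E'\big\|\Pi\big((f'-\Pi f')F_t^j\big)\big\|^2\le CD\Big(\sum_{2\le i\le K}(2K^3/D)^i+8^{-K}e^K\Big)\le CK^6/D,
$$
which proves the first bound.

Next, $r=\int\pi F_t^jd\sigma=1+U_1+U_2+U_3$, with $U_1,U_2$ from Lemma 5.1(2) and
$$
U_3=\int\pi_{[2]}F_t^j\,d\sigma+\int(\pi-\Pi\pi)F_t^j\,d\sigma .
$$
Lemma 5.3(2) gives $\|\pi_{[2]}\|\le CK$. By Lemma 5.1(1) and the first bound, $\mathrm E'|U_3|\le CK^3/\sqrt D\le\delta^2$. If $|r-1|>1/2$, the largest $|U_i|$ exceeds $1/6$, so $1+r\le C(U_1^4+U_2^2+|U_3|)$. Taking expectations proves the second bound. ∎

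### 5.3 The Truncated Likelihood Process

Define
$$
h_j=\int(\hat u^{\rm T}v)^2Z_N^j\,d\sigma,\qquad\tilde h(x)=\int(\hat u^{\rm T}v)^2\widetilde Z_N^x\,d\sigma,
$$
and the event
$$
\mathbb G=\big\{\tfrac12h_j\le\tilde h(x_j)\le\tfrac32h_j\ \text{ for all }j\big\},
$$
which is determined by $(\Sigma_0,\tau_N)$.

**Lemma 5.5.** $\Pr_1(\mathbb G^{\rm c})\le C/L^2$.

*Proof.* We try to construct even functions $\chi_t^j$, determined by $(\Sigma_0,\tau_t)$, such that
$$
\widetilde Z_t^j=\Pi(\chi_t^jZ_t^j),\qquad\|\chi_t^j-1\|_\infty\le2tK^{10}D^{-1/4}.\tag{5.7}
$$
For $t\le N$ the last bound is at most $CQ^{81}/Q^{100}\le1/2$. The function $(\hat u^{\rm T}v)^2$ is nonnegative and lies in $\mathcal V$. So (5.7) at $t=N$, for all $j$, implies $\mathbb G$.

Take $\chi_0^j=1$, and say that step $0$ succeeds if $\pi_0$ is regular. Suppose that steps $0,\dots,t-1$ have succeeded. Put
$$
f^j=\chi_{t-1}^j\pi_{t-1}^j,\qquad\varepsilon^j=\Pi\big((f^j-\Pi f^j)F_t^j\big),\qquad r^j=z_t^j/z_{t-1}^j .
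$$
By the definition of the truncated likelihood,
$$
\widetilde Z_t^j=\Pi(\chi_{t-1}^jZ_t^j)-z_{t-1}^j\varepsilon^j .
$$
Say that step $t$ succeeds if, for all $j$,

- (a) $|r^j-1|\le1/2$ and $\|\varepsilon^j\|\le D^{-1/4}$;
- (b) $\pi_t^j$ is regular.

In that case Lemma 5.3(3) gives $\zeta$ with $\Pi(\zeta\pi_t^j)=\varepsilon^j/r^j$ and $\|\zeta\|_\infty\le2K^{10}D^{-1/4}$. Then $\chi_t^j=\chi_{t-1}^j-\zeta$ satisfies (5.7).

It remains to bound the probability of a first failure at step $t$. Given $(\Sigma_0,\tau_{t-1})$, the law of $M_t$ under $\Pr_1$ has density $r^1$ with respect to its law under $\Pr_0$. Split according to whether $|r^1-1|>1/2$. By Lemma 5.4 and Markov's inequality, (a) fails with conditional probability at most
$$
C\delta^2+\tfrac32L\big(C\delta^2+CK^3D^{-1/4}\big)\le CL\delta^2 .
$$

If (a) has held through step $t$, then $z_t^1\le3^tz_t^j$, because $z_0$ does not depend on $j$. So the $\Pr_1$-probability that this occurs and (b) fails is at most
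$$
3^N\sum_j\Pr\nolimits_j\{\pi_t^j\text{ is not regular}\}\le Le^{-Q}.
$$
This bound also covers step $0$. Summing over $t$ and using (5.1) gives $CNL\delta^2+(N+1)Le^{-Q}\le C/L^2$. ∎

### 5.4 Proof of Theorem 4.1

Let $\Psi(x)=k\,\mathrm E_0[\tilde h(x);\mathbb G]$. For $|x|\le2g$, Lemma 5.1(1) gives
$$
\mathrm E'\|\widetilde Z_t^x\|_*^2\le(1+C\delta)\|\widetilde Z_{t-1}^x\|_*^2 .
$$
Also $\mathrm E_0\|\Pi Z_0\|\le D$ by (5.3), and $|\tilde h(x)|\le\sqrt D\,\|\widetilde Z_N^x\|_*$. Iterating conditionally on $(\Sigma_0,w)$ gives
$$
k\,\mathrm E_0|\tilde h(x)|\le d^3e^{CN\delta}.
$$
So $\Psi$ is analytic in $|x|<2g$ and satisfies this bound. By Cauchy's estimates, its Taylor polynomial $p$ of some degree $r\le C(N\delta+\ln d)$ satisfies $|\Psi-p|\le1/d$ on $[0,g]$. We may assume $r<L$, since otherwise the theorem is trivial.

Let $\theta_j=(2j-1)\pi/(2L)$, so that $x_j=g(1+\cos\theta_j)/2$. Discrete orthogonality of the Chebyshev polynomials gives
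$$
p(x_1)=\frac1L\sum_{j=1}^Lp(x_j)\Big(1+2\sum_{l=1}^r\cos l\theta_1\cos l\theta_j\Big)\le\frac{2r+1}L\sum_{j=1}^L|p(x_j)| .\tag{5.8}
$$

Put $s_j=\mathrm E_0|P_j\hat u|^2$, so that $\sum_js_j\le1$. We have $\mathrm E_0h_j=\mathrm E_j(\hat u^{\rm T}v)^2$. By (S1) and (S2),
$$
\tfrac12(s_j-1/k)\le k\,\mathrm E_j(\hat u^{\rm T}v)^2\le s_j+1/k,\qquad k^2\,\mathrm E_1(\hat u^{\rm T}v)^4\le3 .
$$
The definition of $\mathbb G$ now gives $0\le\Psi(x_j)\le\frac32(s_j+1/k)$, and so $\sum_j|p(x_j)|\le2$. On the other hand, the Cauchy–Schwarz inequality and Lemma 5.5 give
$$
\Psi(x_1)\ge\frac k2\,\mathrm E_1\big[(\hat u^{\rm T}v)^2;\mathbb G\big]\ge\frac{s_1}4-\frac CL .
$$
Together with (5.8), this yields $s_1\le C(r+1)/L$. The theorem follows from (5.1). ∎

## 6. Proofs of Theorems 4.2 and 4.3

### 6.1 Proof of Theorem 4.2

Let $d'$ be an index that maximizes $i\gamma_i^{-3/2}$, and put
$$
g=2\gamma_{d'},\qquad L=\big\lfloor(g/(300\gamma))^{1/2}\big\rfloor .
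$$
Since $\gamma_i^{-3/2}\le d'\gamma_{d'}^{-3/2}/i$ for every $i$,
$$
R_*\le C(L+1)\,\frac{d'}{g^2}\,\ln d .\tag{6.1}
$$
Comparison with the index $\lfloor d^{0.999}\rfloor$ gives $d'\ge d^{0.999}/4$ and $L\le d^{1/3000}$.

We work in $\mathbb R^{d'}$ and pad the samples with zeros. Projecting the output onto $\mathbb R^{d'}$ does not increase its angle to $u_1$. Define $Q$ and $k$ from $d'$. For large $d$,
$$
L\le Q^{1/6},\qquad d^{1.001}\le d'Q,\qquad 2kL\le d^{0.999}.
$$

*A bound for every $L$.* For a unit vector $v$, the covariance $(I+gvv^{\rm T})/(1+g)$ obeys the profile. The Kullback–Leibler divergence of $n$ such samples from samples with covariance $I/(1+g)$ is at most $ng^2/4$. Let $v$ be uniform. An output independent of $v$ succeeds with probability at most $2e^{-d'/4}$. Fano's inequality therefore gives $n\ge cd'/g^2$. By (6.1), this proves the theorem when $L\le C_2\ln d$, for any fixed $C_2$.

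*The case $L>C_2\ln d$.* Take $(\Sigma_0,w)$ from (4.1) in dimension $d'$, and let
$$
\Sigma'=\Sigma_0+\vartheta ww^{\rm T},\qquad\vartheta=\frac g{40d'L^2}.
$$
An algorithm that knows $w$ can turn samples of $N(0,\Sigma_0)$ into samples of $N(0,\frac45\Sigma')$. It adds an independent Gaussian multiple of $w$ and rescales, which takes no memory.

Put $P_0=I-P$, $x_0=0$, $\Delta_j=x_1-x_j$ and $b_j=\vartheta|P_jw|^2$. By concentration of chi-square variables, with probability $1-o(1)$ we have $d'/3\le|P_jw|^2\le3d'$ for all $0\le j\le L$. We work on this event. Note that
$$
\Delta_0\ge0.8g,\qquad\Delta_j=g\sin\frac{j\pi}{2L}\sin\frac{(j-1)\pi}{2L}\ge\frac{g\,j(j-1)}{L^2}\quad(j\ge2).
$$
Therefore $\sum_{j\ne1}b_j/\Delta_j\le0.15$.

The largest eigenvalue of $\Sigma'$ is $1+x_1+t$, where $t>0$ solves $\sum_jb_j/(\Delta_j+t)=1$. Hence $b_1\le t\le2b_1$, and
$$
\frac g{120L^2}\le t\le\frac{3g}{20L^2}.
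$$
Its eigenvector $u_1$ is proportional to $\sum_jP_jw/(\Delta_j+t)$. The squared tangent of the angle between $u_1$ and the range of $P_1$ is
$$
\frac{t^2}{b_1}\sum_{j\ne1}\frac{b_j}{(\Delta_j+t)^2}\le\frac{2t}{\min_{j\ne1}\Delta_j}\cdot0.15\le0.0225 .
$$
So this angle is less than $15^\circ$.

By interlacing, every other eigenvalue of $\Sigma'$ is at most $1+x_1$. So all gaps of $\frac45\Sigma'$ are at least $\frac45t\ge2\gamma$. Moreover $\Sigma'-I$ has rank at most $2kL\le d^{0.999}$, so the gaps of larger index are at least $\frac45x_1\ge\gamma_{d'}$. Thus $\frac45\Sigma'$, padded with zeros, obeys the profile.

The assumed algorithm therefore comes within $45^\circ$ of $u_1$ with probability at least $1/2-o(1)$, and then $|P_1\hat u|\ge1/2$. So $\mathrm E|P_1\hat u|^2\ge1/10$. If $C_2$ is large, Theorem 4.1 gives $n\ge cLd'/g^2$. Now (6.1) completes the proof. ∎

### 6.2 Proof of Theorem 4.3

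The choice of $J$ gives $J\le\ell$ and $\omega\le C\ell^3/n$. Put $\nu=C_3\psi S\ell^7/n$, where $C_3$ is a large absolute constant. Note that $\psi\ge1$ and $S\ge1/(2\gamma^2)$, so $\nu\ge1/n$. By taking $C_1$ large in (4.2), we can make each of
$$
\ell^2\nu,\qquad\psi J^4\omega R,\qquad J\omega^2/\gamma
$$
smaller than any given constant. Call $(\mu,\eta)$ *admissible* if
$$
\gamma/2\le\eta\le1/2,\qquad\lambda_1\le\mu\le\min\{1,\lambda_1+\eta\}.
$$

**Lemma 6.1.** *For admissible $(\mu,\eta)$, the matrix $\mathrm E\Phi$ is a polynomial in $\Sigma$, and $\mathrm E|\Phi u-f(\Sigma)u|^2\le\nu|u|^2$ for all $u$.*

*Proof.* Taking expectations in Algorithm 3.1 proves the first claim. For the second, take $|u|=1$ and let the recursion run forever. A superscript $(i)$ denotes a coordinate in an eigenbasis of $\Sigma$. Put $h_i=\mu-\lambda_i$, so that $\eta+h_i\ge\gamma_i/2$.

The vectors $e_t=(X_tX_t^{\rm T}-\Sigma)y_t$ are martingale differences. The moment assumption and the Cauchy–Schwarz inequality give
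$$
\mathrm E(e_t^{(i)})^2\le\psi\lambda_i\,\mathrm E\,y_t^{\rm T}\Sigma y_t .
$$
In terms of power series, the recursion reads
$$
\sum_ty_t^{(i)}z^t=G_{h_i}(z)\Big(\frac{u^{(i)}}{1-z}+\sum_te_t^{(i)}z^t\Big).\tag{6.2}
$$
By Lemma 3.1, on $|z|=\rho$ the maximum of $|G_h|^2$ is at most $CJ^4/\eta^2$, and its mean is at most $CJ^4\omega\eta^{-1/2}(\eta+h)^{-3/2}$.

Let $V_T=\sum_{t\le T}\rho^{2t}\mathrm E\,y_t^{\rm T}\Sigma y_t$, which is finite. Parseval's identity and the orthogonality of the $e_t$ give
$$
\sum_{t\le T}\rho^{2t}\mathrm E(y_t^{(i)})^2\le CJ^4\Big(\frac{(u^{(i)})^2}{\eta^2\omega}+\frac{\psi\omega\lambda_iV_T}{\gamma^{1/2}\gamma_i^{3/2}}\Big).\tag{6.3}
$$
Multiply by $\lambda_i$ and sum. The coefficient of $V_T$ on the right is $C\psi J^4\omega R\le1/2$. Hence $V_\infty\le CJ^4/(\eta^2\omega)$. Summing (6.3) without weights, and using $\omega\le\sqrt\gamma$, we also get
$$
\sum_t\rho^{2t}\mathrm E|y_t|^2\le\frac{C\psi J^8S}{\eta^2\omega}.\tag{6.4}
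$$

Since $G_h(\rho^2)=1/(\eta+h)$, evaluating (6.2) at $z=\rho^2$ gives
$$
\eta(1-\rho^2)\sum_{t\ge0}\rho^{2t}y_t=f(\Sigma)u+(1-\rho^2)f(\Sigma)\sum_{t\ge0}\rho^{2t}e_t .
$$
The last term has mean square at most $C\psi\omega^2\eta^2SV_\infty\le C\psi J^4\omega S$.

Finally, $\Phi u$ omits the terms with $t>J2^J$ on the left. By the Cauchy–Schwarz inequality and (6.4), their sum has mean square at most $C\psi J^8e^{-2J}S\le C\psi J^4\omega S$. For large $C_3$, the total mean square error is at most $\nu$. ∎

**Lemma 6.2.** *Let $(\mu,\eta)$ be admissible and $y=\Phi_\ell\cdots\Phi_1\xi$.*

1. *With probability at least $1-C\ell\nu$, the number $|y|^{1/\ell}$ is within $2\%$ of $f(\lambda_1)$.*
2. *If $\eta\le\gamma$, then with probability at least $0.99-C\ell\nu$ we have $\sin^2\Theta(y,u_1)\le C\nu$.*

*Proof.* We have $f(\lambda_1)\in[1/2,1]$. By Lemma 6.1, the eigenvalues $f_i$ of $\mathrm E\Phi$ satisfy $|f_i-f(\lambda_i)|\le\sqrt\nu$. Divide every $\Phi_s$ by $f_1$. After this normalization, $\mathrm E\Phi$ fixes $u_1$ and has norm at most $1+C\sqrt\nu$, and $\mathrm E|(\Phi-\mathrm E\Phi)u|^2\le5\nu|u|^2$. So $B_s=\Phi_s\cdots\Phi_1$ satisfies $\mathrm E|B_su|^2\le2|u|^2$ for $s\le\ell$.

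(1) Put $a_s=B_su_1$. The martingale $u_1^{\rm T}a_s$ starts at $1$ and has variance at most $10\ell\nu$. It therefore stays above $1/2$ with probability at least $1-40\ell\nu$. On that event, given $B_\ell$, the variable $u_1^{\rm T}B_\ell\xi$ is Gaussian with standard deviation at least $1/2$. Hence, with probability at least $1-C\ell\nu$,
$$
1/(2n)\le|B_\ell\xi|\le\sqrt{2nd},\tag{6.5}
$$
where the upper bound is Markov's inequality. Taking $\ell$th roots proves (1) when $C_0$ is large.

(2) Now $f(\lambda_2)\le\frac23f(\lambda_1)$, so $\mathrm E\Phi$ has norm at most $3/4$ on $u_1^\perp$. Let $P_\perp$ project onto $u_1^\perp$. Then
$$
\mathrm E|P_\perp a_s|^2\le\tfrac9{16}\mathrm E|P_\perp a_{s-1}|^2+10\nu,
$$
so $\mathrm E|P_\perp a_s|^2\le23\nu$. Let $\mathbb A_s$ be the event that $u_1^{\rm T}a_r\ge1/2\ge|P_\perp a_r|$ for all $r\le s$. Then $\Pr(\mathbb A_\ell)\ge1-C\ell\nu$. Outside a further event of probability $0.01$, we have $\sin^2\Theta(a_\ell,u_1)\le C\nu$.

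On $\mathbb A_s$, subtract from $B_s\xi$ the multiple of $a_s$ that leaves a vector $c_s\perp u_1$. Then
$$
c_s=P_\perp\Phi_sc_{s-1}-\frac{u_1^{\rm T}\Phi_sc_{s-1}}{u_1^{\rm T}a_s}\,P_\perp a_s,\qquad
|c_s|\le|P_\perp\Phi_sc_{s-1}|+|u_1^{\rm T}\Phi_sc_{s-1}| .
$$
Therefore
$$
\mathrm E[|c_s|;\mathbb A_s]\le\big(\tfrac34+2\sqrt{5\nu}\big)\,\mathrm E[|c_{s-1}|;\mathbb A_{s-1}],
$$
and $\mathrm E[|c_\ell|;\mathbb A_\ell]\le0.8^\ell\sqrt d\le n^{-3}$. So $|c_\ell|\le n^{-2}$ on $\mathbb A_\ell$, except with probability $1/n$. By (6.5), $\sin\Theta(y,a_\ell)\le2/n$. This proves (2). ∎

*Proof of Theorem 4.3.* Algorithm 3.2 has at most $\ell$ stages, so it reads at most $\ell^2J2^J\le n$ samples. The initial pair $(1,1/2)$ is admissible.

Suppose that a stage starts with an admissible pair with $\eta>\gamma$, and that Lemma 6.2(1) holds. Then $\eta|y|^{-1/\ell}$ is within $\eta/8$ of $\eta+\mu-\lambda_1$. So the new shift lies in $[\lambda_1,\lambda_1+\eta/2]$, and the next pair is admissible.

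Lemma 6.2(2) applies to the last stage. The total failure probability is at most $0.01+C\ell^2\nu\le0.05$. The counts of stored numbers and operations are immediate, and the bound in bits is proved in Appendix A.2. ∎

## 7. Conclusion

For the gap profiles of Theorem 4.2, one-pass PCA with nearly linear memory has sample complexity $\gamma^{-1/2}\sum_i\gamma_i^{-3/2}$, up to logarithms. This can be polynomially smaller than the earlier online bounds and polynomially larger than what classical PCA needs. Beyond that sample size, the memory restriction costs at most logarithmic factors in accuracy.

The exponents $1.001$ and $0.999$ have not been optimized, but our argument does not reach memory $d^{2-\varepsilon}$. The algorithm treats only the first principal component. The sharp dependence on the dimension of a general principal subspace is not settled here.

## Appendix A. Supplementary Proofs

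### A.1 Proof of Lemma 2.1

Rescale so that $\lambda_1=1$. Let $\xi_i\sim N(0,I_n)$ be the vector of standardized $i$th coordinates of the samples in an eigenbasis. Put
$$
W=\sum_{i\ge2}\lambda_i\xi_i\xi_i^{\rm T},\qquad T=T(z)=(zI-W)^{-1}.
$$
Let $\hat z$ be the largest eigenvalue of the Gram matrix $W+\xi_1\xi_1^{\rm T}$. Almost surely it exceeds that of $W$, and its eigenvector is $T(\hat z)\xi_1$. Hence
$$
\xi_1^{\rm T}T(\hat z)\xi_1=1,\qquad\tan^2\Theta(\hat u,u_1)=\xi_1^{\rm T}WT(\hat z)^2\xi_1 .
$$

Let $T_1=T$. For $i\ge2$, let $T_i$ be the resolvent with the $i$th term of $W$ removed. Then $T_i$ is independent of $\xi_i$. Tail bounds for Gaussian quadratic forms and a union bound give an event of probability at least $0.9$ on which $n/2\le\hat z\le2nd$ and, for all $i$ and all integers $z\in(\hat z,5nd]$,
$$
|\xi_i^{\rm T}T_i\xi_i-\operatorname{tr}T_i|\le\ell\|T_i\|_{\rm F},\qquad
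|T_i\xi_i|^2\le\ell\operatorname{tr}T_i^2,\qquad
\xi_1^{\rm T}WT^2\xi_1\le\ell\operatorname{tr}WT^2 .
$$
For these $z$ we have $0\prec T_i\preceq T$ and $\xi_1^{\rm T}T\xi_1<1$.

Suppose that $m(z):=\operatorname{tr}T^2\le16/n$ at such an integer. Then $\operatorname{tr}T\le1+4\ell/\sqrt n$, and so $\xi_i^{\rm T}T_i\xi_i\le1+8\ell/\sqrt n\le1+\gamma/2$. The Sherman–Morrison formula gives
$$
\operatorname{tr}WT^2=\sum_{i\ge2}\frac{\lambda_i|T_i\xi_i|^2}{(1-\lambda_i\xi_i^{\rm T}T_i\xi_i)^2}\le4\ell S\,m(z).\tag{A.1}
$$
Since $z\,m(z)=\operatorname{tr}T+\operatorname{tr}WT^2$ and $z\ge n/2$, it follows that $m(z)\le8/n$. Then $z$ is at least $\sqrt{n/8}\ge4$ above the spectrum of $W$. Hence $T(z')^2\preceq2T(z)^2$ for $z'\in[z-1,z]$, and in particular $m(z-1)\le16/n$.

The hypothesis $m(z)\le16/n$ holds at $z=\lceil2\hat z\rceil$. By induction it holds at the smallest integer above $\hat z$. There (A.1) gives $\tan^2\Theta(\hat u,u_1)\le2\ell\cdot4\ell S\cdot8/n$. ∎

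### A.2 Finite Precision in Theorem 4.3

After each sample, round every stored number to a multiple of $\epsilon=(nd)^{-C_4}$. Within a stage, linearity shows that the rounded trajectory differs from the exact one by the sum of the responses to the individual rounding errors. Each error is independent of the later samples.

Restart time at an error $\Delta$ in $y$ or in $p_j$. Its response obeys (6.2), with the term $G_{h_i}u^{(i)}/(1-z)$ replaced by
$$
\frac{(1-h_iG_{h_i})\,\Delta^{(i)}}{1-z}\qquad\text{or}\qquad
\frac{(1-h_iG_{h_i})\,\alpha\beta_jz\,\Delta^{(i)}}{(1-z)(1-\beta_jz)} .
$$
On $|z|=\rho$ these are at most $n^C|\Delta^{(i)}|$. Also $\rho^{-2J2^J}\le n^C$. The argument for (6.3) and (6.4) therefore bounds the root mean square response, within one call of Algorithm 3.1, by $n^C|\Delta|$. An error in the running sum passes to the output unchanged. All later calls together increase the mean square by a factor of at most $2$.

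The same estimates bound the second moments of all stored numbers by $(nd)^C$. By Markov's inequality, with probability at least $0.95$ all stored numbers are at most $(nd)^C$, and in every admissible stage $y$ changes by at most $(nd)^C\epsilon$. By (6.5), $|y|\ge3^{-\ell}/(2n)\ge(nd)^{-C}$. So for large $C_4$ the relative change in $y$ is at most $1/n$. This change and the rounding of $\mu$ fit within the slack in the proof of Theorem 4.3. Hence $O(\ell)$ bits per number suffice. ∎
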